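\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Non-uniqueness for 3d Euler with $C^1$ data]{Non-uniqueness for the 3d Euler equation with $C^1$ initial velocity: instantaneous formation of the singular cross}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For the unforced 3d Euler equation on the torus, we construct a $C^1$ initial velocity from which a continuum of bounded solutions satisfying the local energy inequality emanates instantly. Thus, in contrast to dimension two, bounded and even continuous initial vorticity does not give uniqueness in this class. The gradient of the data has modulus of continuity $|\log r|^{-\beta}$ with any prescribed $\beta<1$, and the threshold $\beta=1$ is sharp.
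\end{abstract}

\section{Introduction and statement of the results}

The incompressible Euler equation on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ is
\begin{equation}\label{euler}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0,\qquad v(\cdot,0)=v_0 .
\end{equation}
Its distributional solutions are not unique even for $v_0=0$, see \cite{scheffer,ds1}, so one adds an energy condition. We use the local one from \cite{dr}. A distributional solution $(v,p)\in L^\infty(\mathbb T^3\times(0,T))$ of \eqref{euler} is called \emph{admissible, with dissipation} $\mu$, if $\mu$ is a nonnegative measure and
\begin{equation}\label{lei}
\iint \Bigl(\frac{|v|^2}{2}\,\partial_t\phi+\Bigl(\frac{|v|^2}{2}+p\Bigr)v\cdot\nabla\phi\Bigr)dx\,dt+\int\frac{|v_0|^2}{2}\,\phi(x,0)\,dx=\iint\phi\,d\mu
\end{equation}
for all $\phi\in C_c^\infty(\mathbb T^3\times[0,T))$. In particular, the total energy is at most its initial value for a.e.\ $t$.

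If \eqref{euler} has a Lipschitz solution, then every admissible solution coincides with it \cite{bds}. On the other hand, De Lellis and Sz\'ekelyhidi \cite{ds2} found bounded data with infinitely many admissible solutions. Data for which this happens on every interval $(0,\tau)$ are called \emph{wild}. How regular can wild data be?

In dimension two, the answer is essentially known. Yudovich's energy argument \cite{yud} gives uniqueness whenever the initial vorticity is bounded. Mengual \cite{mengual} found data with vorticity in $L^p$, for any given $2<p<\infty$, that are wild under the global energy inequality. In dimension three, $C^{1,\alpha}$ data are not wild, because they produce a Lipschitz solution for a short time. To our knowledge, it has been open whether Lipschitz or $C^1$ data can be wild, and even whether data with bounded vorticity can. We settle these questions.

\begin{theorem}\label{main}
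Let $\beta\in(0,1)$. There are $T>0$ and a divergence-free $v_0\in C^1(\mathbb T^3)$ with
\begin{equation}\label{modulus}
|\nabla v_0(x)-\nabla v_0(x')|\lesssim \bigl|\log|x-x'|\bigr|^{-\beta},\qquad |x-x'|<1/2,
\end{equation}
for which \eqref{euler} has the following admissible solutions on $(0,T)$:
\begin{itemize}
\item[(a)] a continuous solution $(U,P)$ with zero dissipation;
\item[(b)] for each $s\in[0,1]$, a solution $(v^s,p^s)$ with dissipation $s\mu$. Here $\mu\ge0$ is a fixed continuous function that does not vanish identically on any $\mathbb T^3\times(0,\tau)$.
\end{itemize}
Any two of the fields $U$ and $v^s$, $s\in[0,1]$, differ on $\mathbb T^3\times(0,\tau)$ for every $\tau>0$. Moreover, for some $\gamma>0$,
\begin{equation}\label{close}
|v^s-U|\le 2\exp\bigl(-\tfrac12t^{-1/\gamma}\bigr)\quad\text{a.e.}
\end{equation}
\end{theorem}

{\bf Remark 1.} The two solutions $U$ and $v^0$ both satisfy the local energy \emph{equality}. The scaling $v\mapsto\epsilon v(x,\epsilon t)$ makes the data as small in $C^1$ as we like. Adding dummy variables gives the same result on $\mathbb T^d$ for all $d\ge3$.\smallskip

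{\bf Remark 2.} The solutions $v^s$ are obtained by convex integration. We prove that they are bounded, but not that they are continuous. Theorem \ref{main} says nothing about uniqueness among continuous solutions.\smallskip

The next lemma, a combination of known results, shows that the range of $\beta$ cannot be extended beyond $1$.

\begin{lemma}\label{sharp}
If a divergence-free $v_0$ satisfies \eqref{modulus} with $\beta>1$, then all admissible solutions coincide on some interval $(0,\tau)$.
\end{lemma}
\begin{proof}
The $j$-th Littlewood--Paley piece of $\nabla v_0$ is $O(j^{-\beta})$ in $L^\infty$, so $v_0\in B^1_{\infty,1}$. By \cite{pp}, such data generate a solution in $C([0,\tau];B^1_{\infty,1})$ for some $\tau>0$. This solution is Lipschitz, so the weak--strong uniqueness of \cite{bds} applies.
\end{proof}

We now describe other related work. Under the global energy inequality, wild data are dense in $L^2$ \cite{sw}. This remains true with data and solutions in $C^\alpha$, $\alpha<1/3$ \cite{drs}. H\"older solutions with smaller exponents that satisfy \eqref{lei} were constructed in \cite{isett,dk}. The recent preprints \cite{choi,coic} study non-uniqueness in dimension two with unbounded vorticity. In all these works the wild data are not Lipschitz. The equation is known to be ill-posed in $C^1$ \cite{bl,em}, but in a different sense: the solution instantly leaves that space. This does not by itself destroy uniqueness, as the two-dimensional case shows. Finite-time singularities (see, e.g., \cite{abc}) are also a different phenomenon, since our solutions separate at $t=0$.

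The idea of the proof comes from Denisov's paper \cite{den} on the merging of vortex patches. The ``cross'' $\operatorname{sgn}(x_1x_2)$ of Bahouri and Chemin \cite{bc} generates a hyperbolic flow to which every dyadic scale contributes equally. Denisov's observation is that a flow which does not start from the cross can build it, if vorticity is fed to the hyperbolic point along the incoming separatrix. The rest of the velocity then acts as a strain of lower order.

We use this mechanism at all small scales at once. At scale $e^{-k}$ we place planar vorticity of size $k^{-\beta}$. Its angular profile produces no net strain, so the data are $C^1$. This profile decays very slowly toward the axes, which provides the feed. A smooth hyperbolic flow upsets the balance, a weak cross appears, and from then on the cross feeds itself. By time $t$, the stretching at scale $e^{-k}$ exceeds $k^{10}$ as soon as $k\ge t^{-1/\gamma}$.

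In the plane, this stretching is harmless. In three dimensions, it acts on the third component of the velocity and creates a shear of size at least $ck^{10}$. Since $\int^\infty k^{-10}dk<\infty$, a small turbulent zone drawing energy from this shear can grow from $k=\infty$ to finite $k$ in finite time.

Several tools are borrowed. Lemma \ref{key} is a variant of Lemma 1.2 in \cite{den} and of the key lemma in \cite{ks}. Creating an unbounded strain by deforming a bounded one goes back to \cite{em}, and closed equations in the logarithm of the scale, like \eqref{closed}, appear in \cite{ej}. Vortex stretching by the cross in flows independent of $x_3$ was studied in \cite{jy}. Turbulent zones powered by a singular background flow were used in \cite{sz,mengual}. The appendix follows the method of \cite{ds1,ds2}, with the energy balance added to the system as was done in dimension two in \cite{gk}.

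Our method leaves the following question.\smallskip

{\bf Open problem.} {\it Are there wild data satisfying \eqref{modulus} with $\beta=1$? Can the solutions in Theorem \ref{main} be made continuous?}\smallskip

The paper is organized as follows. In section 2 we define the data and estimate the planar velocity. In section 3 we show that the cross forms, and in section 4 we bound the resulting shear from below. Section 5 contains the construction of the turbulent zone and the proof of Theorem \ref{main}. The convex integration is carried out in the appendix.

\section{The initial configuration and its velocity field}

It is enough to consider $\beta\in(2/3,1)$. We identify $\mathbb T^2$ with $[-\pi,\pi)^2$ and write
\[
z=(x_1,x_2)=|z|(\cos\vartheta,\sin\vartheta),\qquad k=\log\frac1{|z|},\qquad M=k^{1-\beta},\qquad E=\operatorname{diag}(-1,1).
\]
In the open first quadrant $Q$ we also use the coordinate $Z=\log(x_2/x_1)$. Our sign convention is $u=(\partial_2\psi,-\partial_1\psi)$, $\omega=\Delta\psi$.

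Define the angular profile on $Q$ by
\[
g=-\frac{Z}{1+Z^2},
\]
and extend it to be odd in $x_1$ and in $x_2$. As a function of $\vartheta$, it is odd, $\pi/2$-periodic, and has modulus of continuity $C|\log r|^{-1}$. It contains only the modes $\sin4n\vartheta$. Hence $G''+4G=g$ has an odd $\pi/2$-periodic solution $G(\vartheta)\in C^2$, and $G''$ has the same modulus of continuity.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large parameter $k_0$, let
\[
m(k)=k^{-\beta}\bigl(1-\chi(k/k_0)\bigr),\qquad \psi_0=-x_1x_2\,\chi(|z|)+|z|^2m(k)G(\vartheta),
\]
with $m=0$ for $k\le k_0$. Our initial velocity is
\begin{equation}\label{data}
v_0=(\partial_2\psi_0,\,-\partial_1\psi_0,\,\sin x_1).
\end{equation}
Implicit constants will depend only on $\beta$ and $\chi$. Note that $|m'|+|m''|\lesssim k^{-1-\beta}$.

\begin{lemma}\label{reg}
The field $v_0$ is $C^1$ and satisfies \eqref{modulus}.
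\end{lemma}
\begin{proof}
The Hessian of $|z|^2mG$ has the form $\sum_{j=0}^2m^{(j)}(k)H_j(\vartheta)$, where each $H_j$ has modulus of continuity $C|\log r|^{-1}$. It tends to zero at the origin. Let $d=|z-z'|$ be small. If $|z|\le2\sqrt d$, the Hessian is $O(|\log d|^{-\beta})$ at both points. Otherwise the coordinates $(k,\vartheta)$ of the two points differ by $O(\sqrt d)$, so the two Hessians differ by $O(|\log d|^{-1})$.
\end{proof}

Let $(u,P)$ be the Yudovich solution of the 2d Euler equation on $\mathbb T^2$ with initial stream function $\psi_0$, and let $\Phi_t$ be its flow (see \cite{yud,mb}). The velocity is bounded and log-Lipschitz, uniformly in $t$ and $k_0$. The vorticity stays odd in both variables, so the axes are invariant. We split $\omega=\omega^b+\omega^c$ into the transported parts with initial values
\begin{equation}\label{omega0}
\omega^b_0=-\Delta\bigl(x_1x_2\chi(|z|)\bigr),\qquad \omega_0^c=m(k)g+(m''-4m')G .
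\end{equation}
The first one vanishes for $|z|<1$. The second one is Lipschitz in the coordinates $(k,Z)$ on $Q$.

Since $|u(z,t)|\lesssim|z|(1+|k|)$, there is $T_1\in(0,1]$, independent of $k_0$, such that the following holds on $[0,T_1]$:
\begin{itemize}
\item $\omega^b$ vanishes for $|z|<1/2$;
\item along any trajectory that meets $\{k\ge10\}$, the value of $k$ changes at most by a factor of $2$.
\end{itemize}
In particular,
\begin{equation}\label{amp}
|\omega^c(z,t)|\lesssim k^{-\beta},\qquad \omega^c(z,t)=0\quad\text{for }k<k_0/2 .
\end{equation}

Let $u[f]$ denote the velocity given by the Biot--Savart law on $\mathbb R^2$. The field $u-u[\omega^c]$ is harmonic and bounded in $\{|z|<1/2\}$. By symmetry, its gradient near the origin is $\lambda(t)E+O(|z|^2)$. Up to an error $O(\|\omega^c\|_{L^1})$, the coefficient $\lambda(t)$ is the integral of $\omega^b$ against a fixed smooth kernel. That integral equals $1$ at $t=0$ and has bounded time derivative. Decreasing $T_1$ and taking $k_0$ large, we therefore have $0.9\le\lambda(t)\le1.1$ on $[0,T_1]$. In sections 2--4 all times lie in $[0,T_1]$.

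The strain at scale $e^{-k}$ and its time integral are
\[
\Lambda(k,t)=\lambda(t)+\frac4\pi\int_{Q\cap\{|z'|>e^{-k}\}}\frac{x_1'x_2'}{|z'|^4}\,\omega^c(z',t)\,dz',\qquad D(k,t)=\int_0^t\Lambda(k,s)\,ds .
\]
In the coordinates $(k,Z)$,
\begin{equation}\label{dk}
\partial_k\Lambda(k,t)=\frac1\pi\int_{\mathbb R}\frac{\omega^c(k,Z,t)}{\cosh^2Z}\,dZ .
\end{equation}
By \eqref{amp}, $|\partial_k\Lambda|\lesssim k^{-\beta}$ and $|\Lambda|\lesssim M$.

\begin{lemma}\label{key}
Let $|z|=e^{-k}$ with $k\ge k_0/4$. In the disc $|z'|\le2|z|$ we have
\begin{equation}\label{split}
u(z',t)=\Lambda(k,t)Ez'+u\bigl[\omega^c\mathbf 1_{\{|\cdot|<4|z|\}}\bigr](z')+w(z',t),
\end{equation}
where $w$ is smooth in $z'$ and $|\nabla w|\lesssim k^{-\beta}$. Consequently, in that disc,
\begin{equation}\label{loglip}
|u(z,t)-u(z',t)-\Lambda(k,t)E(z-z')|\lesssim k^{-\beta}|z-z'|\log\frac{10|z|}{|z-z'|},
\end{equation}
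and for $z\in Q$,
\begin{equation}\label{logvel}
\Bigl|\frac{u_1}{x_1}+\Lambda(k,t)\Bigr|+\Bigl|\frac{u_2}{x_2}-\Lambda(k,t)\Bigr|\lesssim k^{-\beta}(1+|Z|).
\end{equation}
\end{lemma}
\begin{proof}
Consider the velocity generated by the part of $\omega^c$ in $\{|\cdot|\ge4|z|\}$. Differentiating the Biot--Savart law and using the symmetry, we find that its gradient at the origin is
\[
\bigl(\Lambda(k-\log4,t)-\lambda(t)\bigr)E=\bigl(\Lambda(k,t)-\lambda(t)\bigr)E+O(k^{-\beta}).
\]
In the disc, its second derivatives are bounded by
\[
C\int_{|\zeta|>4|z|}|\zeta|^{-3}|\omega^c(\zeta,t)|\,d\zeta\lesssim k^{-\beta}/|z| .
\]
Together with the description of $u-u[\omega^c]$ above, this gives \eqref{split}.

The middle term of \eqref{split} is generated by a vorticity of size $O(k^{-\beta})$ supported in a disc of radius $4|z|$. The standard log-Lipschitz estimate, rescaled to this disc, gives \eqref{loglip}. For \eqref{logvel}, apply \eqref{loglip} with $z'=(0,x_2)$, where $u_1=0$, and with $z'=(x_1,0)$, where $u_2=0$.
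\end{proof}

\section{The Cauchy problem: formation of the cross}

We first show that, on a wide range of angles, the flow at scale $e^{-k}$ is almost a translation in $Z$.

\begin{lemma}\label{traj}
Let $z(s)$, $0\le s\le t$, be a trajectory in $Q$ with coordinates $k(s),Z(s)$. Suppose that $k(t)=k\ge k_0/2$ and $|Z(t)|\le M$. Then
\begin{equation}\label{tube}
|k(s)-k|+|Z(s)|\lesssim M,\qquad 0\le s\le t,
\end{equation}
and
\[
Z(0)=Z(t)-2D(k,t)+O(k^{1-2\beta}).
\]
\end{lemma}
\begin{proof}
We know that $k/2\le k(s)\le2k$. By \eqref{loglip} with $z'=0$ and by \eqref{logvel},
\[
|\dot k(s)|\lesssim M,\qquad \dot Z(s)=2\Lambda(k(s),s)+O\bigl(k^{-\beta}(1+|Z(s)|)\bigr).
\]
Gr\"onwall's inequality gives \eqref{tube}. Since $|\partial_k\Lambda|\lesssim k^{-\beta}$ and $k^{-\beta}M=k^{1-2\beta}$, we conclude that $\dot Z(s)=2\Lambda(k,s)+O(k^{1-2\beta})$.
\end{proof}

Let $k\ge k_0/2$ and $|Z|\le M$. Lemma \ref{traj}, formula \eqref{omega0} and the Lipschitz continuity of $g$ in $Z$ give
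\[
\omega^c(k,Z,t)=m(k)\,g\bigl(Z-2D(k,t)\bigr)+O(k^{1-3\beta}).
\]
Here the errors are $O(k^{-\beta}k^{1-2\beta})$ from the argument of $g$ and $O(k^{-1-\beta}M)$ from the derivatives of $m$. We substitute this in \eqref{dk}. The region $|Z|>M$ contributes only $O(e^{-2M})$. Since $\beta>2/3$, the errors are integrable in $k$, and we arrive at
\begin{equation}\label{closed}
\Lambda(k,t)=\lambda(t)+\int_0^km(k')\,a\bigl(D(k',t)\bigr)\,dk'+O(k_0^{2-3\beta}),
\end{equation}
where
\[
a(D)=\frac1\pi\int_{\mathbb R}\frac{g(Z-2D)}{\cosh^2Z}\,dZ
=\frac1\pi\int_0^\infty\frac{\sigma}{1+\sigma^2}\Bigl(\frac1{\cosh^2(\sigma-2D)}-\frac1{\cosh^2(\sigma+2D)}\Bigr)d\sigma .
\]
We now fix $k_0$ so large that the error in \eqref{closed} is at most $0.1$.

For $D\ge0$ the last integrand is nonnegative. Keeping only $\sigma\in[2D+1,2D+2]$, we get
\begin{equation}\label{alow}
a(D)\gtrsim\frac{D}{1+D^2},\qquad D\ge0 .
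\end{equation}
The identity $a(0)=0$ expresses the initial balance. The slow decay of $a$ at infinity expresses the feed along the separatrix.

\begin{lemma}\label{stretch}
We have $\Lambda\ge0.8$ for all $k$ and $t$. Moreover, let $\gamma=(1-\beta)/3$. If $k$ is sufficiently large and $t\ge k^{-\gamma}$, then
\[
D(k,t)\ge10\log k .
\]
\end{lemma}
\begin{proof}
Fix $k_1$ and consider $k\le k_1$. The function $\Lambda$ is continuous, and $\Lambda(k,0)\ge0.8$ by \eqref{closed}. As long as $\Lambda>0$ in this range, we have $D\ge0$. Then $a(D)\ge0$, and \eqref{closed} gives $\Lambda\ge0.8$. So this bound persists, and $k_1$ was arbitrary.

Now \eqref{closed} also shows that $\Lambda(k',s)\le\Lambda(k,s)+0.2$ for $k'\le k$. Suppose that $D(k,t)<10\log k$. For $k'\in[k/2,k]$ and $s\in[t/2,t]$ we then have
\[
0.4\,t\le D(k',s)\le10\log k+1,
\]
so $a(D(k',s))\gtrsim t/\log k$ by \eqref{alow}. For $k\ge4k_0$, integrating \eqref{closed} over $s\in[t/2,t]$ gives
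\[
D(k,t)\gtrsim\frac{k^{1-\beta}t^2}{\log k}\ge\frac{k^{\gamma}}{\log k}.
\]
For large $k$ this contradicts $D(k,t)<10\log k$.
\end{proof}

\section{The shear created in the third component}

Let $\theta$ solve
\[
\partial_t\theta+u\cdot\nabla\theta=0,\qquad\theta(z,0)=\sin x_1,
\]
and put $U=(u,\theta)$. Then $(U,P)$ is a continuous solution of \eqref{euler} with data \eqref{data}, independent of $x_3$. Its dissipation is zero. Indeed, $u$ has first derivatives in every $L^p$, $p<\infty$, so it satisfies the planar local energy equality, and $\theta^2$ is transported by $u$. This is the solution in part (a) of Theorem \ref{main}.

To estimate $\nabla\theta$ we need pointwise control of $\nabla u$.

\begin{lemma}\label{grad}
Let $z(s)$ be as in Lemma \ref{traj}, with $k$ sufficiently large. Then $\nabla u$ exists and is continuous in a space-time neighborhood of this trajectory, and
\[
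\nabla u(z(s),s)=\Lambda(k,s)E+O(k^{1-2\beta}),\qquad 0\le s\le t .
\]
\end{lemma}
\begin{proof}
Let $z'(s)$ be another trajectory and put $d(s)=|z'(s)-z(s)|/|z(s)|$. While $d\le1/2$, \eqref{loglip} gives
\[
\Bigl|\frac{d}{ds}\log d\Bigr|\lesssim M+k^{-\beta}|\log d| .
\]
Hence, if $C_1$ is a large constant and $d(s)\le e^{-C_1M}$ for some $s\le t$, then $d(0)\le d(s)^{1/2}$. By \eqref{tube}, $|Z(0)|\lesssim M$. Increasing $C_1$ if necessary, we see that the coordinates $(k,Z)$ of $z(0)$ and $z'(0)$ differ by at most
\[
e^{CM}d(s)^{1/2}\le d(s)^{1/4}.
\]
Since $\omega_0^c$ is Lipschitz in these coordinates,
\begin{equation}\label{holder}
|\omega^c(z',s)-\omega^c(z(s),s)|\lesssim\Bigl(\frac{|z'-z(s)|}{|z(s)|}\Bigr)^{1/4}\quad\text{if}\quad\frac{|z'-z(s)|}{|z(s)|}\le e^{-C_1M}.
\end{equation}
This argument used only \eqref{tube}, so it also applies to all trajectories sufficiently close to $z(\cdot)$. Thus $\omega$ is H\"older continuous in space near the trajectory, uniformly in time. As $\omega$ is also continuous in $(z,s)$, so is $\nabla u$ there.

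Now apply \eqref{split} at the point $z(s)$. The gradient of the middle term is a Calder\'on--Zygmund integral plus a local term of size $O(k^{-\beta})$. By \eqref{holder}, relative distances below $e^{-C_1M}$ contribute $O(e^{-C_1M/4})$ to the integral. By \eqref{amp}, the remaining distances contribute $O(k^{-\beta}M)$. Finally, $\Lambda(k(s),s)=\Lambda(k,s)+O(k^{1-2\beta})$.
\end{proof}

\begin{corollary}\label{shear}
Let $z\in Q$ with $|z|=e^{-k}$ and $|Z|\le1$, where $k$ is sufficiently large, and let $t\ge k^{-\gamma}$. Then $\nabla\theta$ is continuous near $(z,t)$, and
\[
k^{10}\lesssim\partial_1\theta(z,t)\le e^{CM}.
\]
For $0\le s\le t$, the maps $\Phi_s\circ\Phi_t^{-1}$ are $C^1$ near $z$, and their gradients at $z$ are bounded by $e^{CM}$.
\end{corollary}
\begin{proof}
The regularity and the upper bounds follow from Lemma \ref{grad}, because $|\Lambda|\lesssim M$. Along the trajectory that ends at $z$, the vector $\xi=\nabla\theta$ satisfies $\dot\xi=-(\nabla u)^T\xi$. That is,
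\[
\dot\xi_1=\Lambda(k,s)\xi_1+O(k^{1-2\beta})|\xi|,\qquad \dot\xi_2=-\Lambda(k,s)\xi_2+O(k^{1-2\beta})|\xi| .
\]
Initially $\xi_1\ge1/2$ and $\xi_2=0$. Since $\Lambda\ge0.8$ and $k^{1-2\beta}$ is small, the cone $|\xi_2|\le\xi_1$ is invariant. Inside it, $\dot\xi_1/\xi_1=\Lambda(k,s)+O(k^{1-2\beta})$. Therefore $\xi_1(t)\gtrsim e^{D(k,t)}\ge k^{10}$ by Lemma \ref{stretch}.
\end{proof}

\section{Construction of the turbulent zone and proof of the main theorem}

Let $\Gamma\subset\mathbb R^3\times\mathrm{Sym}_3\times\mathbb R^3=\mathbb R^{12}$ be the convex hull of the compact set
\[
\{(w,\;w\otimes w,\;|w|^2w):\ |w|\le1\}.
\]
The following proposition turns solutions of the averaged equations into exact ones. In it, $R$ is the Reynolds stress and $J$ is the turbulent energy flux. The proof is in the appendix.

\begin{proposition}\label{ci}
Let $\bar v,\bar p,R,J$ and $\mu\ge0$ be bounded and continuous on $\mathbb T^3\times(0,T)$, with $R$ symmetric. Put $\bar e=(|\bar v|^2+\tr R)/2$. Suppose that
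\begin{gather}
\dv\bar v=0,\qquad \partial_t\bar v+\dv(\bar v\otimes\bar v+R)+\nabla\bar p=0,\label{sub1}\\
\partial_t\bar e+\dv\bigl((\bar e+\bar p)\bar v+R\bar v+J\bigr)=-\mu\label{sub2}
\end{gather}
hold in distributions, with initial values $v_0$ and $|v_0|^2/2$. Let $\Omega\subset\mathbb T^3\times(0,T)$ be open and let $\delta,\delta':\Omega\to(0,1]$ be continuous. Assume that $R=0$ and $J=0$ outside $\Omega$, and that
\begin{equation}\label{inside}
(0,\;\delta^{-2}R,\;2\delta^{-3}J)\in\operatorname{int}\Gamma\quad\text{in }\Omega .
\end{equation}
Then \eqref{euler} has an admissible solution $(v,p)$ with dissipation $\mu$. It equals $(\bar v,\bar p)$ outside $\Omega$, and $|v-\bar v|\le\delta$, $|p-\bar p|\le\delta'$ a.e.\ in $\Omega$.
\end{proposition}

To check \eqref{inside}, we use the next lemma.

\begin{lemma}\label{interior}
If $A$ is positive definite and $\epsilon>0$ is small, then $(0,\epsilon A,0)\in\operatorname{int}\Gamma$.
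\end{lemma}
\begin{proof}
This point is the barycenter of an even probability measure on the unit ball that dominates a positive multiple of Lebesgue measure. To obtain one, take a small multiple of Lebesgue measure and add symmetric atoms along the eigenvectors of $A$ and an atom at $0$.

Suppose the point were on the boundary of $\Gamma$. A supporting hyperplane would give a nontrivial linear combination of $1$, $w_i$, $w_iw_j$ $(i\le j)$ and $|w|^2w_i$ that is nonnegative on the ball and has zero mean. It would vanish on the ball. This is impossible, since these polynomials are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take $v_0$ from \eqref{data}. By Lemma \ref{reg} and section 4, it remains to construct the solutions $v^s$. The time $T\le T_1$ will be small. Everything we define before applying Proposition \ref{ci} is independent of $x_3$.\smallskip

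\emph{1. The moving zone.} Let
\[
\kappa(t)=t^{-1/\gamma},\qquad r(t)=e^{-\kappa(t)},\qquad q(z,t)=r^{10}\rho(z/r).
\]
Here $\rho$ is smooth, positive in the open disc of radius $1/10$ centered at $(1/2,1/2)$, and zero outside it. The function $r$ is increasing and $\dot r/r\lesssim\kappa^2$. A direct calculation gives
\begin{equation}\label{qeq}
\partial_tq+\dv\Bigl(q\,\frac{\dot r}{r}\,z\Bigr)=12\,\frac{\dot r}{r}\,q .
\end{equation}
On the support of $q(\cdot,t)$ we have $\kappa\le k\le\kappa+1$ and $|Z|\le1$. In particular $t\ge k^{-\gamma}$, so Corollary \ref{shear} applies there if $T$ is small.\smallskip

\emph{2. The mean flow.} Let $\varphi$ solve
\[
\partial_t\varphi+u\cdot\nabla\varphi=\tfrac12\partial_1q,\qquad\varphi(\cdot,0)=0,
\]
and put $\bar\theta=\theta+\varphi$. Then $\varphi$ is continuous and $|\varphi|\lesssim r^9$. For $s\le t$ we have $|\nabla^2q(\cdot,s)|\lesssim r(t)^8$. Duhamel's formula and Corollary \ref{shear} show that $\nabla\varphi$ is continuous near the support of $q$, and that on this support
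\[
|\nabla\varphi|\lesssim e^{CM}r^8\le1 .
\]
Hence $\kappa^{10}\lesssim\partial_1\bar\theta\lesssim e^{CM}$ there. Define
\begin{equation}\label{mu}
\mu=q\Bigl(\tfrac12\,\partial_1\bar\theta-18\,\frac{\dot r}{r}\Bigr),
\end{equation}
with $\mu=0$ where $q=0$. Since $\dot r/r\lesssim\kappa^2\ll\kappa^{10}$, the function $\mu$ is positive wherever $q$ is. It is continuous and satisfies $\mu\le r^9$. This is the step that uses the cross: the zone gains more energy from the shear than it needs for its growth.\smallskip

\emph{3. The averaged equations.} Fix $s\in[0,1]$. We store the fraction $1-s$ of the surplus in the function $h$ given by
\[
\partial_th+u\cdot\nabla h=(1-s)\mu,\qquad h(\cdot,0)=0 .
\]
It is continuous and $0\le h\le r^9$. Put
\[
\bar v=(u,\bar\theta),\qquad \bar p=P-q-\tfrac23h,\qquad R=qR_0+\tfrac23hI,\qquad J=\tfrac32\,q\,W,
\]
where
\[
R_0=\begin{pmatrix}1&0&-1/2\\0&1&0\\-1/2&0&1\end{pmatrix},\qquad W=\Bigl(\frac{\dot r}{r}z-u,\;0\Bigr).
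\]

In the first two components of \eqref{sub1}, the term $\dv R$ cancels the change of pressure. What remains is the planar Euler equation. The third component is $\partial_t\bar\theta+\dv(u\bar\theta)-\frac12\partial_1q=0$, which holds by the definition of $\varphi$.

Next,
\[
\bar e=\tfrac12|u|^2+\tfrac12\bar\theta^2+\tfrac32q+h,
\]
and the horizontal part of the flux in \eqref{sub2} is
\[
(\bar e+P)u-\tfrac12q\bar\theta\,(1,0)+\tfrac32q\Bigl(\frac{\dot r}{r}z-u\Bigr).
\]
We use the planar energy equality, the identity $(\partial_t+u\cdot\nabla)\bar\theta^2=\bar\theta\,\partial_1q$, and \eqref{qeq}. The left-hand side of \eqref{sub2} becomes
\[
\tfrac12\bar\theta\,\partial_1q-\tfrac12\partial_1(q\bar\theta)+18\,\frac{\dot r}{r}\,q+(1-s)\mu=-\mu+(1-s)\mu=-s\mu .
\]
So \eqref{sub2} holds with dissipation $s\mu$. The initial values are $v_0$ and $|v_0|^2/2$, because $q$, $h$ and $\varphi$ tend to zero uniformly as $t\to0$.\smallskip

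\emph{4. The exact solutions.} Let
\[
\Omega=\{q+h>0\},\qquad\delta=\sqrt r,\qquad\delta'=\tfrac12(P-\bar p).
\]
Outside $\Omega$ we have $R=0$ and $J=0$. The matrix $R_0$ is positive definite. By Lemma \ref{interior}, there is $\epsilon>0$ such that $(0,\frac23\epsilon I,0)$ and all points $(0,\epsilon R_0,j)$ with $j$ small enough lie in $\operatorname{int}\Gamma$. Now
\[
(0,\delta^{-2}R,2\delta^{-3}J)=\frac{q}{\epsilon r}\Bigl(0,\;\epsilon R_0,\;\frac{3\epsilon W}{\sqrt r}\Bigr)+\frac{h}{\epsilon r}\Bigl(0,\;\tfrac23\epsilon I,\;0\Bigr).
\]
On the support of $q$ we have $|W|\lesssim\kappa^2r\ll\sqrt r$. In $\Omega$, the two coefficients are nonnegative and their sum lies in $(0,1)$ if $T$ is small. Since $0\in\Gamma$, condition \eqref{inside} follows.

Proposition \ref{ci} gives an admissible solution $(v^s,p^s)$ with dissipation $s\mu$. It satisfies $|v^s-U|\le\delta+|\varphi|\le2\sqrt r$, which is \eqref{close}.\smallskip

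\emph{5. The solutions are different.} The set $\Omega$ lies in $\{|z|\le\sqrt r\}$, since $k$ changes at most by a factor of $2$ along trajectories. So all our pressures equal $P$ for $|z|>\sqrt r$. If two of our velocities agree on $(0,\tau)$, their pressures have the same gradient. Hence the pressures agree as well, and so do the dissipations.

This excludes $v^s=v^{s'}$ for $s\ne s'$. It also excludes $v^s=U$, because $p^s\le\bar p+\delta'<P$ a.e.\ in $\Omega$, and $\Omega$ meets $\mathbb T^3\times(0,\tau)$ for every $\tau>0$.
\end{proof}

\section{Appendix: convex integration with the local energy balance}

In this section we prove Proposition \ref{ci}. Write $y=(t,x)$. A \emph{state} is a point $S=(\mathsf m,\Sigma,e,f)\in\mathbb R^3\times\mathrm{Sym}_3\times\mathbb R\times\mathbb R^3$. Consider the linear system
\begin{equation}\label{linear}
\dv\mathsf m=0,\qquad\partial_t\mathsf m+\dv\Sigma=0,\qquad\partial_te+\dv f=-\mu .
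\end{equation}
We look for a solution of \eqref{linear} whose values have the form
\[
S(v,p)=\Bigl(v,\;v\otimes v+pI,\;\tfrac12|v|^2,\;\bigl(\tfrac12|v|^2+p\bigr)v\Bigr).
\]

For a compactly supported probability measure $\nu$ on $\mathbb R^3$, let $S(\nu,p)=\int S(v,p)\,d\nu(v)$. This state depends only on $p$ and on the moments $\int(v,v\otimes v,|v|^2v)\,d\nu$. The map from (moments, $p$) to states is affine for each fixed $p$. It is a homeomorphism of $\mathbb R^{13}$, because $p=(\tr\Sigma-2e)/3$. The quantity
\[
V(S)=2e-|\mathsf m|^2
\]
is the variance of $\nu$.

For $y\in\Omega$, let $\mathcal U_y$ be the set of states $S(\nu,p)$ such that $|p-\bar p(y)|<\delta'(y)$ and the moments of $(v-\bar v(y))/\delta(y)$ under $\nu$ lie in $\operatorname{int}\Gamma$. The set $\{(y,S):y\in\Omega,\ S\in\mathcal U_y\}$ is open and bounded. If $S\in\overline{\mathcal U_y}$ and $V(S)=0$, then $S=S(v,p)$ with $|v-\bar v(y)|\le\delta(y)$ and $|p-\bar p(y)|\le\delta'(y)$.

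By hypothesis, the continuous field
\[
S_0=\bigl(\bar v,\;\bar v\otimes\bar v+R+\bar pI,\;\bar e,\;(\bar e+\bar p)\bar v+R\bar v+J\bigr)
\]
solves \eqref{linear}. It equals $S(\bar v,\bar p)$ outside $\Omega$. By \eqref{inside}, $S_0(y)\in\mathcal U_y$ for $y\in\Omega$.\smallskip

\emph{Step 1: segments.} Let $S\in\mathcal U_y$. By Carath\'eodory's theorem,
\[
S=\sum_{i=1}^{13}\alpha_iS(v_i,p),\qquad|v_i-\bar v(y)|\le\delta(y)\le1,
\]
where $\alpha_i\ge0$, $\sum\alpha_i=1$, and we may assume that $\alpha_1$ is the largest weight. Then
\[
V(S)\le\sum_i\alpha_i|v_i-v_1|^2\le24\max_i\alpha_i|v_i-v_1| .
\]
Take an index $i$ at which the maximum is attained. The two points $S\pm\alpha_i(S(v_i,p)-S(v_1,p))$ are still convex combinations of the $S(v_j,p)$. Put
\[
S'=\tfrac12\alpha_i\bigl(S(v_i,p)-S(v_1,p)\bigr).
\]
Since $S$ corresponds to an interior point of $\Gamma$, the segment $[S-S',S+S']$ lies in $\mathcal U_y$. The $\mathsf m$-component of $S'$ has length at least $V(S)/48$.\smallskip

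\emph{Step 2: localized waves.} Put $\mathsf a=v_i-v_1$ and $\mathsf b=(v_i+v_1)/2$. Choose a unit vector $n\perp\mathsf a$ and let $\eta=(-\mathsf b\cdot n,\,n)\in\mathbb R^4$. Then
\[
S(v_i,p)-S(v_1,p)=(\mathsf a,\;\mathsf a\otimes\mathsf b+\mathsf b\otimes\mathsf a,\;N),
\]
where $N\in\mathbb R^4$ collects the last two components. Since $v_i\cdot n=v_1\cdot n=\mathsf b\cdot n$, we have $N\cdot\eta=0$.

Let $\zeta$ be a smooth cutoff supported in a space-time ball, with $0\le\zeta\le1$ and $\zeta=1$ on the concentric ball of half the radius. For large $\ell$, define
\begin{gather*}
F=\ell^{-3}\curl\bigl(\zeta\sin(\ell\eta\cdot y)\;n\times\mathsf a\bigr),\qquad\mathsf m=\Delta F,\\
\Sigma=\mathsf m\otimes\mathsf b+\mathsf b\otimes\mathsf m-(\partial_t+\mathsf b\cdot\nabla)(\nabla F+\nabla F^T),\\
(e,f)=\ell^{-1}|\eta|^{-2}\dv_y\bigl(\zeta\sin(\ell\eta\cdot y)\,(N\otimes\eta-\eta\otimes N)\bigr).
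\end{gather*}
Here $\curl$, $\Delta$ and $\nabla$ act in $x$. We have $\dv F=0$, and the matrix in the last line is antisymmetric. So this field solves \eqref{linear} with $\mu=0$. The operator $\partial_t+\mathsf b\cdot\nabla$ annihilates the phase $\eta\cdot y$, and $n\times(n\times\mathsf a)=-\mathsf a$. Therefore, after multiplication by $\alpha_i/2$, the field equals
\[
\zeta\cos(\ell\eta\cdot y)\,S'+O(1/\ell)
\]
uniformly. In particular, it tends weakly to zero as $\ell\to\infty$.\smallskip

\emph{Step 3: iteration.} Suppose that $S_j$ is continuous and $S_j(y)\in\mathcal U_y$ in $\Omega$. By openness and continuity, the segment from Step 1 at a point $y_0$, recentered at $S_j(y)$, stays uniformly inside $\mathcal U_y$ for $y$ near $y_0$. By Vitali's covering theorem, we can choose finitely many disjoint balls $B_l\Subset\Omega$ on which this holds, with centers $y_l$, such that
\[
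\sum_l|B_l|\,V(S_j(y_l))^2\ge\frac12\int_\Omega V(S_j)^2\,dy .
\]
Place the wave of Step 2 in each ball, and call the sum of these waves $X_j$. For large $\ell$, the field $S_{j+1}=S_j+X_j$ again takes values in $\mathcal U_y$, and
\begin{equation}\label{gain}
\|X_j\|_{L^2}^2\ge c\int_\Omega V(S_j)^2\,dy,\qquad|\langle X_j,X_i\rangle_{L^2}|\le2^{-i-j}\quad(i<j),
\end{equation}
with an absolute constant $c>0$.

The fields $S_j$ are uniformly bounded. By the almost orthogonality in \eqref{gain}, $\sum_j\|X_j\|_{L^2}^2<\infty$ and $S_j$ converges in $L^2$ to some $S_\infty$. The first inequality in \eqref{gain} gives $V(S_\infty)=0$ a.e.\ in $\Omega$. Hence $S_\infty=S(v,p)$, with the required bounds on $v-\bar v$ and $p-\bar p$.

Each $X_j$ is a smooth solution of the homogeneous system with compact support in $\Omega$. So $S_\infty$ equals $S_0$ outside $\Omega$ and satisfies the same weak formulation of \eqref{linear} as $S_0$, including the initial values. For $S_\infty=S(v,p)$, this formulation is exactly \eqref{euler} and \eqref{lei}. \qed

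\end{document}
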